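\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\co}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\shEnd}{\underline{\operatorname{End}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}

\title[Deformations of gerbes without Azumaya algebras]
{Infinitesimal deformations of gerbes without Azumaya algebras}
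\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth proper rational threefold with a square-zero
extension on which every vector bundle is trivial. It follows that, in
characteristic zero, neither the resolution property nor the
representability of torsion gerbes by Azumaya algebras is stable under
infinitesimal deformation.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{BGNT2} Bressler, Gorokhovsky, Nest and Tsygan described the
deformations of a gerbe on a $C^\infty$ manifold over an Artin algebra by
means of a twisted DGLA of Hochschild cochains. The same twist had appeared
in their work \cite{BGNT1} on Azumaya algebras. Since a torsion gerbe on a
compact $C^\infty$ manifold always comes from an Azumaya algebra
\cite{GB}, it is natural to ask whether stacks are needed at all in the
torsion case. Suppose that a gerbe is represented by an Azumaya algebra, and
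that it is deformed infinitesimally, together with the underlying space, to
another torsion gerbe. A given algebra may well fail to follow the
deformation. Can it always be replaced by one, possibly of much larger rank,
which does?

We show that in algebraic geometry the answer is negative, already for
first order deformations of the trivial gerbe. The reason is that a first
order deformation can destroy all nontrivial vector bundles at once. Here is
the precise statement; its proof is completed in Section \ref{sec:proof}.

\begin{thm1}
Let $R=\CC[t]/(t^2)$, and for a smooth variety $X$ let $X_0$ denote the
trivial square-zero extension of $X$ by $\Omega^2_X$. There exist a smooth
proper rational threefold $X$ over $\CC$, a square-zero extension $X'$ of
$X$ by $\Omega^2_X$, and a flat deformation $X_R$ of $X_0$ over $R$ with
the following properties.
\begin{enumerate}
\item The schemes $X$ and $X_0$ have the resolution property, and
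$\Br'(X)=\Br'(X_0)=0$.
\item If $Z=X'$ or $Z=X_R$, then every vector bundle on $Z$ is trivial, and
$Z$ does not have the resolution property.
\item If $Z=X'$ or $Z=X_R$, then $\Br(Z)=0$ and
$\Br'(Z)\cong(\QQ/\ZZ)^{25}$.
\end{enumerate}
\end{thm1}

The notation is as follows. The group $\Br'(Z)$ is the torsion subgroup of
the \'etale cohomology group $H^2(Z;\Gm)$, which classifies $\Gm$-gerbes on
$Z$. The subgroup $\Br(Z)$ consists of the classes of Azumaya algebras. A
noetherian scheme has the \emph{resolution property} if every coherent sheaf
on it is a quotient of a vector bundle. Vector bundles have finite rank and
carry no equivariant structure.

By (1), all the gerbes in (3) are deformations of the trivial gerbe. Theorem
1 thus says that neither the equality $\Br=\Br'$ nor the resolution property
depends only on the reduced scheme, even when the latter is smooth, and that
neither is preserved by flat deformation over the dual numbers. The same
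holds for the property of being a quotient stack (Corollary
\ref{cor:stack}). The phenomenon belongs to characteristic zero: almost all
reductions of $X'$ modulo a prime have the resolution property (Corollary
\ref{cor:families}).

Whether $\Br=\Br'$ is a question of Grothendieck \cite{GB}. By a theorem of
Gabber \cite{dJ} it holds for schemes with an ample line bundle. The
resolution property and its relation to quotient stacks are studied in
\cite{EHKV,Totaro}. Gross \cite{Gross} proved that every separated algebraic
surface, reduced or not, has the resolution property, so the dimension in
Theorem 1(2) is the smallest possible. Perling and Schr\"oer \cite{PS}
constructed nontrivial vector bundles on many proper schemes without line
bundles, and discussed the possibility that all proper schemes carry them.

Our extension $X'$ is the three-dimensional analogue of Hartshorne's
nonprojective square-zero extension of $\PP^2$ by $\Omega^2$
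\cite[Exercise III.5.9]{Hartshorne}. It depends on a line bundle $L$ on $X$.
In Hartshorne's example a line bundle extends only if its degree is zero. In
ours a vector bundle $E$ extends only if $L\cdot\ch_2(E)=0$. We obtain this
by taking the trace of the obstruction class, as in the theory of the
semiregularity map \cite{BF}.

A semistable bundle with vanishing Chern classes is flat. Voisin
\cite{Voisin} used this principle on complex tori, where the absence of
divisors takes care of semistability. An algebraic variety has plenty of
divisors, and on a projective threefold there are many unstable bundles with
vanishing Chern classes. The main step is to find a \emph{smooth} variety on
which such bundles do not exist.

\begin{thm2}
There exist a smooth proper rational threefold $X$ and a line bundle $L$ on
$X$ such that
\begin{equation*}
L\cdot\ch_2(E)\le 0
\end{equation*}
for every vector bundle $E$ on $X$, with equality only if $E$ is trivial.
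\end{thm2}

This is an inequality of Bogomolov type with no stability hypothesis. The
variety $X$ is obtained from $\PP^3$ by blowing up $24$ points and flopping
$12$ lines. Applied to line bundles, the theorem shows that none of them is
nef except the trivial one; smooth toric threefolds with this weaker
property were found by Fujino and Payne \cite{FP}. The passage to higher
rank uses a form of Bogomolov's instability theorem \cite{Bog},
\cite[\S7.3]{HL}.

We have not been able to decide whether the variety $X$ in Theorem 1 can be
chosen projective. Our method also does not give an example which is smooth
over an Artin algebra; see Remark \ref{rem:limits}.

Section \ref{sec:prel} collects the results which we quote. Section
\ref{sec:semistable} shows how contracted curves force semistability. The
threefold $X$ is constructed in Section \ref{sec:threefold}, where Theorem 2
is proved. Section \ref{sec:extensions} defines $X'$ and $X_R$ and computes
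the obstruction to extending a vector bundle. Theorem 1 and its corollaries
are deduced in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, schemes are separated and of finite type over $\CC$.

\subsection{Brauer groups}
For every $n\ge1$ the Kummer sequence gives an exact sequence
\begin{equation}\label{eq:kummer}
0\to\Pic(Z)/n\to H^2(Z;\mu_n)\to\Br'(Z)[n]\to0 .
\end{equation}
The middle term does not change when $Z$ is replaced by
$Z_{\mathrm{red}}$. The group $\Br'$ is a birational invariant of smooth
proper varieties \cite[III, \S7]{GB}. In particular it vanishes for rational
ones.

\subsection{Ample families}\label{sub:families}
A regular separated noetherian scheme has an ample family of line bundles.
The pull-back of an ample family under an affine morphism is an ample family,
and a noetherian scheme with an ample family has the resolution property.
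See \cite[Expos\'e II, \S2.2]{SGA6}.

\subsection{Semistable sheaves}
Let $Y$ be a smooth projective threefold and $H$ an ample $\QQ$-divisor.
Denote by $N^1(Y)$ the real vector space of numerical classes of divisors,
and put
\begin{equation*}
q(\xi,\xi')=\xi\cdot\xi'\cdot H,\qquad q(\xi)=q(\xi,\xi).
\end{equation*}
By the Hodge index theorem, $q$ is negative definite on the orthogonal
complement of $H$. Semistability always means slope semistability with
respect to $H$.

\begin{thm}[Bogomolov; {\cite[Theorem 7.3.1]{HL}}]\label{thm:bog}
A semistable torsion free sheaf $G$ of rank $r$ on $Y$ satisfies
$2r\,\ch_2(G)\cdot H\le q(c_1(G))$.
\end{thm}

\begin{thm}[{\cite[Theorem 2]{Simpson}}, \cite{UY}]\label{thm:flat}
A semistable vector bundle $E$ on $Y$ with $c_1(E)\cdot H^2=0$ and
$\ch_2(E)\cdot H=0$ is a successive extension of unitary flat bundles.
\end{thm}

If $Y$ is simply connected, then $H^1(Y;\co_Y)=0$, and such a bundle is
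trivial.

\subsection{The Atiyah class}\label{sub:atiyah}
Let $E$ be a vector bundle on a smooth variety $X$, given on an affine cover
$\{U_i\}$ by matrices $g_{ij}$ with $g_{ij}g_{jk}=g_{ik}$. We write a \v Cech
$p$-cochain with values in $\shEnd(E)\otimes\Omega^m_X$ as a family of
matrices of $m$-forms $c_{i_0\ldots i_p}$, each regarded as a map from the
trivialization on $U_{i_p}$ to the one on $U_{i_0}$. In this notation
\begin{equation*}
(\check\partial c)_{ijk}=g_{ij}c_{jk}-c_{ik}+c_{ij}g_{jk},\qquad
(c\cup c')_{ijk}=c_{ij}\wedge c'_{jk}
\end{equation*}
for $1$-cochains $c,c'$.

The matrices $a_{ij}=dg_{ij}$ form a cocycle. Up to sign, its class $a$ is
the Atiyah class of $E$. The class $\tr(a\cup a)\in H^2(X;\Omega^2_X)$ is a
nonzero universal multiple of the class of $\ch_2(E)$ in Hodge cohomology
\cite{Atiyah}.

\begin{lemma}\label{lem:central}
Let $\phi\in H^1(X;\shEnd(E))$ and
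$\psi\in H^1(X;\shEnd(E)\otimes\Omega^2_X)$. Then
\begin{equation*}
\tr\bigl((\psi\cup\phi+\phi\cup\psi)\cup a\bigr)=0
\quad\text{in }H^3(X;\Omega^3_X).
\end{equation*}
\end{lemma}

\begin{proof}
Differentiating the cocycle identity
$g_{ij}\phi_{jk}-\phi_{ik}+\phi_{ij}g_{jk}=0$ gives
$a\cup\phi+\phi\cup a=-\check\partial(d\phi)$. So $a\cup\phi=-\phi\cup a$ in
cohomology. The class $\psi\cup a$ has even cohomological degree and $\phi$
has form degree zero. Hence the symmetry of the trace gives
\begin{equation*}
\tr(\phi\cup\psi\cup a)=\tr(\psi\cup a\cup\phi)=-\tr(\psi\cup\phi\cup a).
\qedhere
\end{equation*}
\end{proof}

\section{Contracted curves and semistability}\label{sec:semistable}

This section gives a condition on a morphism $f:Y\to X$ under which the
conclusion of Theorem \ref{thm:flat} holds for bundles pulled back from $X$,
without any assumption of semistability. As before, $Y$ is a smooth
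projective threefold with an ample $\QQ$-divisor $H$.

\subsection{Timelike classes}

\begin{definition}
A class of $1$-cycles $\gamma$ on $Y$ is \emph{timelike} if
$\gamma\cdot H>0$ and the form $q$ is negative definite on the hyperplane
$\gamma^\perp=\{\xi\in N^1(Y)\mid\gamma\cdot\xi=0\}$.
\end{definition}

\begin{lemma}\label{lem:cone}
Let $\gamma$ be timelike. If $\xi\in N^1(Y)$ satisfies $q(\xi)\ge0$ and
$q(\xi,H)>0$, then $\gamma\cdot\xi>0$.
\end{lemma}

\begin{proof}
By the Hodge index theorem the classes $\xi$ in question form a convex set.
This set contains $H$ and does not meet $\gamma^\perp$.
\end{proof}

\begin{prop}\label{prop:semistable}
Let $\gamma$ be timelike, and let $E$ be a vector bundle on $Y$ with
$c_1(E)=0$ in $N^1(Y)$ and $\ch_2(E)\cdot H\ge0$. Suppose that
$\gamma\cdot c_1(F)\le0$ for every saturated subsheaf $F\subset E$. Then $E$
is semistable and $\ch_2(E)\cdot H=0$.
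\end{prop}

\begin{proof}
Multiplying $H$ by a positive real number affects neither the hypotheses nor
the conclusion, so we assume $q(H)=1$. For $\nu$ orthogonal to $H$ write
$|\nu|^2=-q(\nu)$.

Let $0=F_0\subset F_1\subset\dots\subset F_k=E$ be the Harder--Narasimhan
filtration. Let $r_j$ be the rank of $G_j=F_j/F_{j-1}$, and write
\begin{equation*}
\xi_j=c_1(G_j)/r_j=s_jH+\nu_j,\qquad q(\nu_j,H)=0 .
\end{equation*}
Then $s_1>\dots>s_k$. Put $S=\sum_jr_js_j^2$. Applying Theorem
\ref{thm:bog} to each $G_j$ we get
\begin{equation}\label{eq:bogsum}
0\le2\ch_2(E)\cdot H\le\sum_jr_j\,q(\xi_j)=S-\sum_jr_j|\nu_j|^2 .
\end{equation}

Suppose that $k\ge2$, so that $S>0$. Consider the class
\begin{equation*}
\xi=\sum_jr_js_j\xi_j=SH+\sum_jr_js_j\nu_j .
\end{equation*}
The Cauchy--Schwarz inequality and \eqref{eq:bogsum} give
\begin{equation*}
\Bigl|\sum_jr_js_j\nu_j\Bigr|^2\le S\sum_jr_j|\nu_j|^2\le S^2 .
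\end{equation*}
Thus $q(\xi)\ge0$ and $q(\xi,H)=S>0$, and Lemma \ref{lem:cone} shows that
$\gamma\cdot\xi>0$. On the other hand, summation by parts and the vanishing
of $c_1(E)$ give
\begin{equation*}
\xi=\sum_{j=1}^{k-1}(s_j-s_{j+1})\,c_1(F_j).
\end{equation*}
The sheaves $F_j$ are saturated, so $\gamma\cdot\xi\le0$. This is a
contradiction.

Hence $k=1$. Then $\xi_1=0$, and \eqref{eq:bogsum} shows that
$\ch_2(E)\cdot H=0$.
\end{proof}

\subsection{Curves which sweep out a divisor}

\begin{lemma}\label{lem:curves}
Let $Q\subset Y$ be a divisor isomorphic to $\PP^1\times\PP^1$, and let
$\gamma$ be the class of the lines of one of its rulings. Let $E$ be a vector
bundle on $Y$ which is trivial on each of these lines. Then
$\gamma\cdot c_1(F)\le0$ for every saturated subsheaf $F\subset E$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $F$. Since $E/F$ is torsion free, $F$ is a subbundle
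of $E$ outside a closed set $B$ of codimension at least two. The inclusion
therefore induces a map from the line bundle $\det F$ to $\bigwedge^rE$ which
vanishes nowhere outside $B$. The lines of the ruling cover the divisor $Q$,
so one of them is not contained in $B$. On this line we obtain a nonzero map
from $\det F$ to a trivial bundle. So $\det F$ has nonpositive degree there.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $f:Y\to X$ be a birational morphism onto a smooth proper threefold, and
assume that $Y$ is simply connected. Let $Q_1,\ldots,Q_m\subset Y$ be
divisors isomorphic to $\PP^1\times\PP^1$, and suppose that $f$ contracts
the lines of one ruling of $Q_i$, of class $\gamma_i$. Suppose that
$\gamma=\sum_i\gamma_i$ is timelike. Choose $n>0$ such that $nH$ is integral,
and put $L=\co_X(f_*(nH))$.

Then $L\cdot\ch_2(E)\le0$ for every vector bundle $E$ on $X$, with equality
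only if $E$ is trivial.
\end{prop}

\begin{proof}
Suppose that $L\cdot\ch_2(E)\ge0$, and put $\widetilde E=f^*(E\oplus E^\vee)$.
Then $c_1(\widetilde E)=0$, and by the projection formula
\begin{equation*}
nH\cdot\ch_2(\widetilde E)=2L\cdot\ch_2(E)\ge0 .
\end{equation*}
The bundle $\widetilde E$ is trivial on every curve contracted by $f$. By
Lemma \ref{lem:curves} it satisfies the hypotheses of Proposition
\ref{prop:semistable}. It is therefore semistable with
$\ch_2(\widetilde E)\cdot H=0$, and it is trivial by Theorem \ref{thm:flat}.

Since $f_*\co_Y=\co_X$, the bundle $E\oplus E^\vee=f_*\widetilde E$ is
trivial. The projection onto $E$ is given by a constant matrix, because $X$
is proper. So $E$ is trivial.
\end{proof}

\section{The threefold}\label{sec:threefold}

We now construct a morphism $f:Y\to X$ to which Proposition
\ref{prop:criterion} applies.

\subsection{Points and lines}
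Let $p_1,\ldots,p_{24}$ be distinct points of $\PP^3$, and let $\ell_i$, for
$1\le i\le12$, be the line through $p_{2i-1}$ and $p_{2i}$. Let $V$ be the
blow-up of $\PP^3$ at the $24$ points. Denote by $h$ the pull-back of the
hyperplane class and by $P_1,\ldots,P_{24}$ the exceptional planes.

\begin{lemma}\label{lem:points}
The points can be chosen, with rational coordinates, so that the lines
$\ell_i$ are pairwise disjoint and the class $A=h-\frac15\sum_kP_k$ is ample.
\end{lemma}

\begin{proof}
Both conditions are Zariski open in the irreducible variety of $24$-tuples of
distinct points, in which rational points are dense. It therefore suffices to
satisfy each condition separately. This is clear for the first one.

For the second one, take three quartic surfaces which meet transversally in
$64$ points, and let the $p_k$ be $24$ of these. The strict transforms of the
quartics have class $4h-\sum P_k$, and they have only the other $40$ points
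in common. So this class is nef. The class $Nh-\sum P_k$ is ample for
$N\gg0$, and $5h-\sum P_k$ lies strictly between the two. It is therefore
ample.
\end{proof}

Fix such a choice. The strict transforms $C_i\subset V$ of the lines
$\ell_i$ are disjoint, and they have normal bundle $\co(-1)^{\oplus2}$. Let
$Y\to V$ be the blow-up of all the $C_i$. Its exceptional divisors $Q_i$ are
isomorphic to $C_i\times\PP^1$. Let $\gamma_i$ be the class of the curves
$C_i\times\{\mathrm{pt}\}$.

\subsection{The flop}

\begin{lemma}\label{lem:flop}
There exist a smooth proper variety $X$ and a morphism $f:Y\to X$ which
restricts to the projection $C_i\times\PP^1\to\PP^1$ on each $Q_i$ and is an
isomorphism outside $\bigcup Q_i$. The construction is defined over $\QQ$.
\end{lemma}

\begin{proof}
The only issue is that $X$ should be a scheme rather than an algebraic space.

First consider a single line $\ell_i$, and let $Y_i$ be obtained from $\PP^3$
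by blowing up $p_{2i-1}$, $p_{2i}$ and then $C_i$. This is a toric
construction. Let $e_1,e_2,e_3,-e_1-e_2-e_3$ generate the rays of the fan of
$\PP^3$, with $\ell_i$ corresponding to the cone $\langle e_1,e_2\rangle$.
The two blow-ups of points add the rays $u=e_1+e_2+e_3$ and $v=-e_3$, and the
blow-up of $C_i$ adds the ray $e_1+e_2=u+v$. Omit this last ray, and divide
the cone $\langle e_1,u,e_2,v\rangle$ along $\langle u,v\rangle$. We obtain
a smooth complete toric threefold $X_i$ and a morphism $Y_i\to X_i$ which
contracts $Q_i$ in the required way.

The variety $X_i$ contains $\PP^3\setminus\ell_i$ as an open subset, and the
lines $\ell_k$ with $k\ne i$ are closed in $X_i$. Glue the twelve varieties
$X_i\setminus\bigcup_{k\ne i}\ell_k$ along their common open subset
$\PP^3\setminus\bigcup_k\ell_k$, and call the result $X$. The same gluing
applied to the $Y_i$ gives $Y$. So we obtain a morphism $f:Y\to X$, which is
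surjective, and proper because it is proper over each chart. Since $Y$ is
proper over $\CC$, it follows that $X$ is separated and proper.
\end{proof}

\begin{lemma}\label{lem:cohomology}
The variety $X$ is rational, $\Pic(X)\cong\ZZ^{25}$, and
\begin{equation*}
H^1(X;\co_X)=H^0(X;\Omega^2_X)=H^1(X;\Omega^2_X)=0 .
\end{equation*}
\end{lemma}

\begin{proof}
The smooth varieties $X$ and $V$ are isomorphic in codimension one, which
gives the first two claims. The variety $Y$ is obtained from $\PP^3$ by
blowing up points and rational curves. So $H^q(Y;\Omega^p_Y)=0$ for $p\ne q$.
Finally, pull-back under a birational morphism of smooth proper varieties is
injective on Hodge cohomology.
\end{proof}

\subsection{The intersection form}
We keep the notation $h$, $P_k$, $A$ for the pull-backs of these classes to
$Y$. The classes $h,P_1,\ldots,P_{24},Q_1,\ldots,Q_{12}$ form a basis of
$N^1(Y)$.

\begin{lemma}\label{lem:timelike}
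For every sufficiently small rational $b>0$, the class $H=A-b\sum_iQ_i$ is
ample and $\gamma=\sum_i\gamma_i$ is timelike with respect to $H$.
\end{lemma}

\begin{proof}
Ampleness for small $b$ follows from the ampleness of $A$ on $V$. Since
$\gamma$ is effective, $\gamma\cdot H>0$. Negative definiteness on the fixed
hyperplane $\gamma^\perp$ is an open condition on a quadratic form. So it
suffices to check it for the form $q_0(\xi)=\xi^2\cdot A$, which corresponds
to $b=0$.

On $V$ we have $h^3=P_k^3=1$, and products of distinct classes among
$h,P_1,\ldots,P_{24}$ vanish. For classes $D,D'$ pulled back from $V$ we have
\begin{equation*}
Q_i\cdot D\cdot D'=0,\qquad Q_i^2\cdot D=-C_i\cdot D,\qquad
\gamma_i\cdot D=C_i\cdot D .
\end{equation*}
Moreover $\gamma_i\cdot Q_i=-1$ and $C_i\cdot A=1-\frac25=\frac35$. Hence, for
$\xi=xh+\sum y_kP_k+\sum z_iQ_i$,
\begin{equation*}
q_0(\xi)=x^2-\Sigma,\qquad
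\gamma\cdot\xi=12x+\sum_ky_k-\sum_iz_i ,
\end{equation*}
where $\Sigma=\frac15\sum y_k^2+\frac35\sum z_i^2$. If $\gamma\cdot\xi=0$,
the Cauchy--Schwarz inequality gives
\begin{equation*}
144\,x^2\le\Bigl(24\cdot5+12\cdot\frac53\Bigr)\Sigma=140\,\Sigma .
\end{equation*}
So $q_0(\xi)\le-\Sigma/36$, which is negative unless $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
The variety $Y$ is smooth, projective and rational, hence simply connected.
By Lemmas \ref{lem:flop} and \ref{lem:timelike}, Proposition
\ref{prop:criterion} applies to $f:Y\to X$.
\end{proof}

\section{Square-zero extensions}\label{sec:extensions}

In this section $X$ is any smooth proper threefold and $L$ is any line bundle
on $X$. We attach to $L$ a family of square-zero extensions of $X$, and find
a numerical condition on the vector bundles which they carry.

\subsection{Construction}
Choose an affine cover $\{U_i\}$ of $X$ on which $L$ is trivial, with
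transition functions $l_{ij}$. The forms $\theta_{ij}=d\log l_{ij}$ form a
cocycle. Its class $\theta\in H^1(X;\Omega^1_X)$ is, up to a nonzero
constant, the first Chern class of $L$.

Regard $\co_X\oplus\Omega^2_X$ as a sheaf of commutative algebras in which
$\Omega^2_X$ is an ideal of square zero. This is the structure sheaf of
$X_0$. The map $u\mapsto\theta_{ij}\wedge du$ is a derivation from $\co_X$
to $\Omega^2_X$. Therefore the formula
\begin{equation*}
\tau_{ij}(u+\omega)=u+\omega+t\,\theta_{ij}\wedge du,\qquad
u\in\co_X,\quad\omega\in\Omega^2_X,
\end{equation*}
defines a $\CC[t]$-algebra automorphism of $(\co_X\oplus\Omega^2_X)[t]$ over
$U_i\cap U_j$, and $\tau_{ij}\tau_{jk}=\tau_{ik}$. Gluing by means of the
$\tau_{ij}$ we obtain a flat proper family
\begin{equation*}
\mathcal X\to\Spec\CC[t].
\end{equation*}
Its fiber at $t=0$ is $X_0$.

\begin{definition}\label{def:extensions}
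Let $X'$ be the fiber of $\mathcal X$ at $t=1$, and let $X_R$ be the base
change of $\mathcal X$ to $R=\CC[t]/(t^2)$.
\end{definition}

Thus $X'$ is a square-zero extension of $X$ by $\Omega^2_X$, and $X_R$ is a
flat deformation of $X_0$. Both have $X$ as their reduced scheme. Rescaling
$\Omega^2_X$ shows that all fibers of $\mathcal X$ with $t\ne0$ are isomorphic
to $X'$.

\subsection{The obstruction}

\begin{prop}\label{prop:obstruction}
Let $E$ be a vector bundle on $X$ which extends to a vector bundle on $X'$
or on $X_R$. Then $L\cdot\ch_2(E)=0$.
\end{prop}

\begin{proof}
Refine the cover so that the extension of $E$ is trivial on each $U_i$. Write
its transition matrix on $U_i\cap U_j$ as a matrix $G_{ij}$ in the chart of
$\mathcal X$ over $U_i$. The cocycle condition then reads
\begin{equation}\label{eq:cocycle}
G_{ij}\,\tau_{ij}(G_{jk})=G_{ik}.
\end{equation}
We use the conventions of \ref{sub:atiyah}. In particular $\theta$ is
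represented by the cochain $\theta_{ij}g_{ij}$, and
$(\theta\cup a)_{ijk}=g_{ij}\,\theta_{ij}\wedge dg_{jk}$.

In the case of $X'$, write $G_{ij}=g_{ij}+\chi_{ij}$, where $\chi_{ij}$ is a
matrix of $2$-forms. The $\Omega^2_X$-component of \eqref{eq:cocycle} is
\begin{equation*}
\check\partial\chi+\theta\cup a=0 .
\end{equation*}

In the case of $X_R$, write
$G_{ij}=g_{ij}+\psi_{ij}+t\phi_{ij}+t\chi_{ij}$, where $\phi_{ij}$ is a
matrix of functions and $\psi_{ij}$, $\chi_{ij}$ are matrices of $2$-forms.
The components of \eqref{eq:cocycle} in $\Omega^2_X$, $t\co_X$ and
$t\Omega^2_X$ are
\begin{equation*}
\check\partial\psi=0,\qquad\check\partial\phi=0,\qquad
\check\partial\chi+\psi\cup\phi+\phi\cup\psi+\theta\cup a=0 .
\end{equation*}

In either case pass to cohomology, multiply by $a$ on the right and take the
trace. In the second case the terms containing $\phi$ and $\psi$ cancel by
Lemma \ref{lem:central}. We obtain
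\begin{equation*}
\theta\cup\tr(a\cup a)=0\quad\text{in }H^3(X;\Omega^3_X)\cong\CC .
\end{equation*}
Up to a nonzero constant, the left hand side is the intersection number
$L\cdot\ch_2(E)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

From now on $X$ and $L$ are those of Theorem 2, as constructed in Section
\ref{sec:threefold}, and $X'$, $X_R$ are given by Definition
\ref{def:extensions}. We restate Theorem 1 for these schemes.

\begin{thm1}
Let $Z=X'$ or $Z=X_R$.
\begin{enumerate}
\item The schemes $X$ and $X_0$ have the resolution property, and
$\Br'(X)=\Br'(X_0)=0$.
\item Every vector bundle on $Z$ is trivial, and $Z$ does not have the
resolution property.
\item $\Br(Z)=0$ and $\Br'(Z)\cong(\QQ/\ZZ)^{25}$.
\end{enumerate}
\end{thm1}

\begin{proof}
(1) The variety $X$ is smooth, and the inclusion $X\subset X_0$ has a finite
retraction $X_0\to X$. By \ref{sub:families} both schemes have an ample
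family of line bundles, hence the resolution property.

Since $X$ is smooth, proper and rational, $\Br'(X)=0$. So \eqref{eq:kummer}
gives
\begin{equation}\label{eq:h2}
H^2(X;\mu_n)=\Pic(X)/n .
\end{equation}
Every line bundle on $X$ extends to $X_0$ by means of the retraction. Hence
$\Pic(X_0)$ maps onto $H^2(X_0;\mu_n)=H^2(X;\mu_n)$, and $\Br'(X_0)=0$.

(2) Let $\mathcal E$ be a vector bundle of rank $r$ on $Z$, and let $E$ be its
restriction to $X$. Proposition \ref{prop:obstruction} gives
$L\cdot\ch_2(E)=0$. By Theorem 2, $E$ is trivial.

Let $\mathcal I\subset\co_Z$ be the ideal of $X$. For $Z=X'$ it is
$\Omega^2_X$. For $Z=X_R$ it has a filtration by ideals with successive
quotients $\Omega^2_X$, $\co_X$, $\Omega^2_X$. So $\mathcal I\mathcal E$ is a
successive extension of sheaves $\co_X^{\oplus r}$ and
$(\Omega^2_X)^{\oplus r}$, and $H^1(Z;\mathcal I\mathcal E)=0$ by Lemma
\ref{lem:cohomology}. A global basis of $E$ therefore lifts to global
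sections of $\mathcal E$. These form a basis, because $\mathcal I$ is
nilpotent. Thus $\mathcal E$ is trivial.

The same filtration and the vanishing of $H^0(X;\Omega^2_X)$ show that the
ring $\Lambda=\Gamma(Z;\co_Z)$ is $\CC$ for $Z=X'$ and $R$ for $Z=X_R$. Let
$\mathfrak m\subset\co_Z$ be the ideal of a closed point. If $\mathfrak m$
were a quotient of a vector bundle, it would be generated by its global
sections. These are nonunits of $\Lambda$, so they are nilpotent, whereas
$\mathfrak m$ is not. So $Z$ does not have the resolution property.

(3) Let $\mathcal A$ be an Azumaya algebra on $Z$. By (2) it is trivial as a
vector bundle. So $\Gamma(Z;\mathcal A)$ is a free $\Lambda$-module, and the
homomorphism of algebras
\begin{equation*}
\Gamma(Z;\mathcal A)\otimes_\Lambda\co_Z\to\mathcal A
\end{equation*}
is an isomorphism. Restricting it to a closed point we see that
$\Gamma(Z;\mathcal A)\otimes_\Lambda\CC$ is a matrix algebra. Hence
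$\Gamma(Z;\mathcal A)$ is an Azumaya algebra over the local Artin ring
$\Lambda$, and so a matrix algebra. This proves that $\Br(Z)=0$.

By (2) we also have $\Pic(Z)=0$. Now \eqref{eq:kummer} and \eqref{eq:h2} give
\begin{equation}\label{eq:brauer}
\Br'(Z)[n]=H^2(Z;\mu_n)=H^2(X;\mu_n)=\Pic(X)/n .
\end{equation}
Passing to the limit over $n$ and using Lemma \ref{lem:cohomology}, we obtain
\begin{equation*}
\Br'(Z)\cong\Pic(X)\otimes\QQ/\ZZ\cong(\QQ/\ZZ)^{25}. \qedhere
\end{equation*}
\end{proof}

The identification \eqref{eq:brauer} describes the gerbes explicitly. For a
line bundle $M$ on $X$, the $\mu_n$-gerbe of $n$-th roots of $M$ extends
uniquely to $Z$. The associated $\Gm$-gerbe is trivial on $X$. On $Z$ it is
not represented by any Azumaya algebra, unless $M$ is an $n$-th power.

Recall that a \emph{quotient stack} is the quotient of an algebraic space by
a linear algebraic group.

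\begin{cor}\label{cor:stack}
There exists a proper Deligne--Mumford stack over $\CC$ which is not a
quotient stack, although it is a square-zero extension of a smooth quotient
stack.
\end{cor}

\begin{proof}
Take $n\ge2$ and a line bundle $M$ on $X$ which is not an $n$-th power. The
gerbe $\mathcal G$ of $n$-th roots of $M$ is smooth and proper. It is the
quotient of the complement of the zero section in $M$ by $\Gm$, acting through
the $n$-th power map. Let $\mathcal G'$ be its extension to $X'$. By
\cite[Theorem 3.6]{EHKV}, a $\mu_n$-gerbe over $X'$ is a quotient stack only
if its class in $\Br'(X')$ lies in $\Br(X')$. The class of $\mathcal G'$ is
nonzero by \eqref{eq:brauer}, and $\Br(X')=0$.
\end{proof}

\begin{cor}\label{cor:families}
\leavevmode
\begin{enumerate}
\item In the flat proper family $\mathcal X\to\Spec\CC[t]$, the resolution
property and the equality $\Br=\Br'$ hold for the fiber at $t=0$ and fail for
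all other closed fibers.
\item There exist $N\ge1$ and a flat proper scheme over $\ZZ[1/N]$ whose
closed fibers all have the resolution property, and whose generic fiber does
not.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim follows from Theorem 1, since the fibers with $t\ne0$ are
isomorphic to $X'$.

For the second one, note that $X$, $L$ and $X'$ are defined over $\QQ$. They
extend to $\ZZ[1/N]$ for some $N$, with $X$ smooth and proper. Let $X_p$ and
$X'_p$ be the fibers over a prime $p\nmid N$. The Frobenius endomorphism of
$\co_{X'_p}$ kills the ideal of $X_p$, so it defines an affine morphism
$X'_p\to X_p$. By \ref{sub:families}, $X'_p$ has an ample family of line
bundles. The generic fiber does not have the resolution property, because
this property would be inherited by its base change $X'$ to $\CC$.
\end{proof}

\begin{remark}\label{rem:limits}
There are two limits to the method. First, it requires a nonprojective
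variety. If $D$ were an ample divisor on $X$, then $f^*D$ would lie in
$\gamma^\perp$ and satisfy $q(f^*D)>0$, so $\gamma$ could not be timelike.
Second, a scheme which is smooth over an Artin algebra carries its relative
tangent bundle. So Theorem 1(2) cannot hold for a flat deformation of $X$
itself, which is why we deform the nonreduced scheme $X_0$. We do not know
whether $\Br=\Br'$ holds for all infinitesimal deformations of smooth
projective varieties.
\end{remark}

\end{document}
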